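\documentclass[12pt,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\re}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Hy}{\mathbb{H}}
\newcommand{\rp}{\mathbb{RP}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\TO}{\mathrm{TOP}/\mathrm{O}}
\newtheorem{prop}{Proposition}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{thm}{Theorem}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}

\begin{document}
\title[Exotic smoothings in higher Teichm\"uller theory]{Exotic Smooth Structures and Maximal Submanifolds in Higher Teichm\"uller Theory}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $X$ be a closed hyperbolic $p$-manifold. The $\Hy^{p,q}$-convex cocompact representations of $\pi_1X$ fill entire components of the representation variety. Each preserves a unique complete maximal submanifold, much as a convex $\rp^2$ structure determines a hyperbolic affine sphere. We show that the group does not determine the smooth structure on the quotient of this submanifold. Every closed arithmetic hyperbolic manifold of simplest type and dimension $p\ge10$ has finite covers for which these quotients realize exponentially many pairwise non-diffeomorphic smoothings. The proof bends hyperbolic space along crossing walls, following an arbitrary piecewise linear homeomorphism, and then closes up the resulting local model in a finite cover.
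\end{abstract}

\section{Introduction}

A convex $\rp^2$ structure on a closed surface determines an invariant hyperbolic affine sphere. The quotient of the affine sphere is a Riemann surface with a cubic differential, and Labourie and Loftin proved that these data parametrize the deformation space \cite{La,Lo1}. Loftin later showed that they also describe how the structure degenerates along necks \cite{Lo2}. So one studies a higher Teichm\"uller space through the intrinsic geometry of a canonical invariant submanifold.

This approach now extends to all dimensions. Let $X$ be a closed hyperbolic $p$-manifold, and let $\Hy^{p,q}$ be pseudo-hyperbolic space. Beyrer--Kassel proved that the $\Hy^{p,q}$-convex cocompact representations $\rho\colon\pi_1X\to\mathrm{PO}(p,q+1)$ form a union of connected components of the space of all representations \cite{BK}. Seppi--Smith--Toulisse proved that each such $\rho$ preserves a unique complete maximal spacelike $p$-submanifold \cite{SST}. Its quotient is a closed smooth manifold, which we denote by $N_\rho$.

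For $p=2$, the first invariant of $N_\rho$ is its conformal structure. In higher dimensions one must first ask which manifold $N_\rho$ is. For $p\ge5$, it is homeomorphic to $X$ by a theorem of Farrell--Jones \cite{FJ1}. For $q=0$, it is isometric to $X$ by Mostow rigidity. We show that in general it need not be diffeomorphic to $X$.

\begin{thm}\label{main}
Let $M$ be a closed arithmetic hyperbolic manifold of simplest type and dimension $p\ge10$. There are an integer $q$, a constant $c$, and finite covers $X_m\to M$ of degree proportional to $m$, with the following property. The group $\pi_1X_m$ has at least $2^m/(cm)$ representations $\rho$ which are $\Hy^{p,q}$-convex cocompact, and for which the manifolds $N_\rho$ are homeomorphic to $X_m$ and pairwise non-diffeomorphic.
\end{thm}

All but at most one of these manifolds are exotic smoothings of $X_m$, and so admit no hyperbolic metric. We detect them by a class $\delta(\rho)$ in the group $[X,\TO]$ of concordance classes of smooth structures on $X$. This class depends only on the boundary map of $\rho$. It is constant along deformations, and it does not change when $q$ is increased. This gives the following consequence.

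\begin{cor}\label{components}
For every $q'\ge q$, the representations in Theorem \ref{main} lie in distinct components of $\mathrm{Hom}(\pi_1X_m,\mathrm{PO}(p,q'+1))$, and no two of these components are related by an automorphism of $\pi_1X_m$. At most one of them contains a representation preserving a totally geodesic copy of $\Hy^p$.
\end{cor}

Theorem \ref{main} is deduced from a more precise result, which shows that every homotopy sphere of dimension at least $7$ appears in this way.

\begin{thm}\label{precise}
Let $\Sigma$ be a homotopy $j$-sphere, $j\ge7$, which embeds in $S^p$ with trivial normal bundle, where $p\ge j+3$. Let $M$ be a closed arithmetic hyperbolic $p$-manifold of simplest type. Then there are an integer $q$ and a finite cover $X_1\to M$ such that, for every $m$, some $m$-fold cyclic cover $X_m\to X_1$ has
\begin{itemize}
\item disjoint closed connected oriented totally geodesic $j$-dimensional submanifolds $C_1,\dots,C_m$, and
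\item $\Hy^{p,q}$-convex cocompact representations $\rho_I$ of $\pi_1X_m$, indexed by the subsets $I\subset\{1,\dots,m\}$,
\end{itemize}
for which the restriction of $\delta(\rho_I)-\delta(\rho_\emptyset)$ to $C_i$ is the class of $C_i\#\Sigma$ if $i\in I$, and is zero if $i\notin I$.
\end{thm}

The embedding hypothesis holds for every $\Sigma$ once $p\ge2j+1$. It holds for every homotopy $7$-sphere once $p\ge10$, since these are Brieskorn links in $S^9$ \cite{Br}.

We do not bound $q$, and so we say nothing about the anti-de Sitter case $q=1$. Nor do we settle the corresponding question for affine spheres, namely whether two closed convex $\rp^p$ manifolds can be homeomorphic without being diffeomorphic.

\subsection{Maximal submanifolds and higher Teichm\"uller theory}
The first components of discrete faithful representations in higher rank and higher dimension came from convex projective structures, by work of Benoist \cite{Be}. See \cite{Wi} for the general program. Barbot found such components in anti-de Sitter geometry, and he raised the question of whether all quasi-Fuchsian representations there are deformations of Fuchsian ones \cite{Ba}. Danciger--Gu\'eritaud--Kassel introduced $\Hy^{p,q}$-convex cocompactness \cite{DGK}. For surface groups it gives the maximal representations, whose maximal surfaces were studied by Collier--Tholozan--Toulisse \cite{CTT}. Lee--Marquis \cite{LM} and Monclair--Schlenker--Tholozan \cite{MST} constructed examples for groups which are not lattices.

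The closest earlier result concerning smooth structures is in \cite{SST}. The existence of $N_\rho$ is used there to show that certain non-smoothable aspherical manifolds have no such representations. Our theorem is the corresponding failure of uniqueness. It is also an analogue of the theorem of Farrell--Jones that exotic smoothings of hyperbolic manifolds can be negatively curved \cite{FJ2}. Their metrics are made by a surgery inside a large ball. No such surgery is available here, since a representation cannot be changed in a ball.

Our representations are built by bending. Johnson--Millson bend along disjoint hypersurfaces \cite{JM}, and branched versions appear in \cite{BS,MST,Mo}. We need walls which cross in very complicated patterns, and most of the work lies in realizing a prescribed pattern in a closed manifold.

Several ideas come from elsewhere. Solving a linear counting problem and then matching pieces in finite covers follows Agol \cite{Ag}. Lemma \ref{good} is a combination argument in the style of Baker--Cooper \cite{BC}. Piecewise linear isometric maps go back to Zalgaller \cite{Za}. Our version uses the identity $y(y-u)=0$ for $y=\max(u,0)$, which is familiar from the study of neural networks \cite{RSL}. The identity in Proposition \ref{balanced} is a form of the Brianchon--Gram relation.

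\subsection{Outline}
In Section \ref{top}, we define $\delta(\rho)$. We also encode $\Sigma$ in a homogeneous piecewise linear homeomorphism $g$ of $\re^p$.

In Section \ref{germs}, we construct two isometric piecewise linear embeddings of $\re^p$ into some $\re^{p,q}$, whose projections to $\re^p$ differ by $g$. We then place this pair in a finite family which is balanced, in the sense that each type of wall continues equally often in all directions.

In Section \ref{closing}, we show that every balanced family is realized by a pattern of walls in a finite cover of $M$. In Section \ref{final}, we bend along this pattern and compute $\delta$.

\section{Definitions and topology}\label{top}

\subsection{Spacelike graphs}
Let $W=\re^{p,q+1}$ and $\hat\Hy=\{w:\langle w,w\rangle=-1\}$, so that $\Hy^{p,q}=\hat\Hy/\pm1$. The space $\mathcal T$ of negative definite $(q+1)$-planes in $W$ is contractible. For $T\in\mathcal T$, let $\pr_T$ be the projection to the Euclidean space $W/T\cong T^\perp$.

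A \emph{spacelike graph} is a set $N\subset\hat\Hy$ which every $\pr_T$ maps homeomorphically onto $W/T$, and whose distinct points satisfy $\langle w,w'\rangle<-1$. We use convex cocompactness only through the following known facts.

\begin{thm}\label{known}
Let $X$ be a closed hyperbolic $p$-manifold, $p\ge3$, and let $\Gamma=\pi_1X$.
\begin{enumerate}
\item A representation by which $\Gamma$ acts properly and cocompactly on a spacelike graph is $\Hy^{p,q}$-convex cocompact. The $\Hy^{p,q}$-convex cocompact representations form a union of components \cite[\S1.4 and Theorem 1.3]{BK}.
\item Such a representation $\rho$ is Anosov. Its boundary map $\xi$, from $\partial\Hy^p$ to the isotropic lines of $W$, is continuous and depends continuously on $\rho$. It lifts to a map into isotropic rays, any two of which pair negatively. Every continuous equivariant map from $\Hy^p$ to an invariant spacelike graph extends continuously by $\xi$ \cite{DGK,GW,BK}.
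\item Such a $\rho$ preserves a unique complete maximal spacelike $p$-submanifold. This is a spacelike graph, on which $\Gamma$ acts properly and cocompactly \cite{SST}.
\end{enumerate}
\end{thm}

The lift of $\xi$ is unique up to sign. We fix it, and we lift $\rho$ to $\mathrm O(W)$ and invariant graphs to $\hat\Hy$ accordingly. The sign plays no role below.

\subsection{The smoothing class}
Assume $p\ge5$. A \emph{linearization} of $X$ is a vector bundle $\eta$ together with an isomorphism of microbundles from the tangent microbundle of $X$ to $\eta$. In other words, it is a continuous family of homeomorphisms $\lambda_x$ from a neighborhood of $x$ to a neighborhood of $0\in\eta_x$, with $\lambda_x(x)=0$.

A linearization has a class in the abelian group $[X,\TO]$, and this class is unchanged under isotopy. A smooth structure determines a linearization, and this gives a bijection from concordance classes of smooth structures to $[X,\TO]$, under which the hyperbolic structure corresponds to $0$. For $j\ge7$, the group $\pi_j(\TO)$ is the group $\Theta_j$ of homotopy $j$-spheres. The only nonzero homotopy group below degree $7$ is $\pi_3=\Z/2$. See \cite[Essays IV and V]{KS}. For a closed connected oriented $j$-manifold $C$, the class of $C\#\Sigma$ is the pullback of $\Sigma\in\Theta_j$ by a degree one map $C\to S^j$.

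Let $\rho$ be convex cocompact. Choose a continuous equivariant map $x\mapsto T_x$ from $\Hy^p$ to $\mathcal T$. The spaces $\eta_x=W/T_x$ form a vector bundle over $X$. Two isotropic vectors with the same projection to $\eta_x$ pair non-negatively. So $\pr_{T_x}\circ\xi$ is an injection, and hence a homeomorphism, from $\partial\Hy^p$ to the sphere of rays in $\eta_x$. Extend it radially from $x$ to a homeomorphism $\Hy^p\to\eta_x$. This is a linearization of $X$, and we define $\delta(\rho)$ to be its class. Since $\mathcal T$ is contractible, the class does not depend on the choice of $T_x$.

\begin{lem}\label{delta}
\begin{enumerate}
\item The class $\delta(\rho)$ is locally constant in $\rho$, and is unchanged by the inclusion $\mathrm O(p,q+1)\subset\mathrm O(p,q'+1)$.
\item If $\phi$ is an equivariant homeomorphism from $\Hy^p$ onto an invariant spacelike graph, then $\delta(\rho)$ is the class of
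$$\lambda_x(y)=\pr_{T_x}(\phi(y)-\phi(x)).$$
\item If $N_\rho$ and $N_{\rho'}$ are diffeomorphic, then $\delta(\rho)$ and $\delta(\rho')$ lie in the same orbit of $\mathrm{Isom}(X)$. The converse also holds.
\end{enumerate}
\end{lem}

\begin{proof}
For (1), the planes $T_x$ and the map $\xi$ can be chosen continuously along a path of representations. To increase $q$, add the new negative directions to each $T_x$.

For (2), the map $\lambda_x$ is a homeomorphism $\Hy^p\to\eta_x$ taking $x$ to $0$. It extends to the spheres at infinity by $\pr_{T_x}\circ\xi$. The Alexander trick isotopes it to the radial extension, continuously and equivariantly in $x$.

For (3), Farrell--Jones rigidity \cite{FJ1} gives a homeomorphism $\phi\colon X\to N_\rho$ inducing the identity on $\Gamma$. Each $\pr_T$ is a diffeomorphism on the maximal submanifold. So (2) shows that $\delta(\rho)$ is the class of the smooth structure pulled back by \emph{any} such $\phi$.

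Now let $f\colon N_\rho\to N_{\rho'}$ be a diffeomorphism. By Mostow rigidity, there is an isometry $\iota$ of $X$ such that $f\phi\iota^{-1}$ induces the identity on $\Gamma$. Hence $\delta(\rho)=\iota^*\delta(\rho')$. The converse holds because concordant smooth structures are diffeomorphic \cite{KS}.
\end{proof}

\subsection{An exotic cone}
From now on, $K\subset\re$ is a number field and $V$ is a Euclidean $p$-space defined over $K$. \emph{Rational} means defined over $K$. A map is \emph{homogeneous} if it commutes with positive scalars.

Fix a rational $j$-plane $E_0\subset V$ and a vector $n\notin E_0$. Let $g$ be a homogeneous homeomorphism of $V$ which is the identity on a neighborhood of $E_0-\{0\}$. The germs $h\mapsto g(x+h)-g(x)$, for $x\in E_0+n$, define a map $E_0+n\to\mathrm{TOP}$ which is trivial outside a compact set. Let $\theta(g)\in\pi_j(\TO)$ be its class. Equivalently, $\theta(g)$ is the restriction to $E_0+n$ of the class of the smooth structure pulled back by $g$.

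\begin{lem}\label{cone}
For $\Sigma$ as in Theorem \ref{precise}, there is a rational piecewise linear map $g$ of this kind with $\theta(g)=\pm\Sigma$.
\end{lem}

\begin{proof}
We begin with a standard argument; compare \cite{Le}. Let $b=p-j-1\ge2$, and let $Y$ be the complement in $S^p$ of an open tubular neighborhood of $\Sigma$. Then $\partial Y=\Sigma\times S^b$. By general position $Y$ is simply connected, and by Alexander duality the inclusion of a meridian $S^b\to Y$ is a homotopy equivalence.

Write $\Sigma$ as a union of two disks $D_\pm$. Then $Y$ is a simply connected $h$-cobordism from $D_-\times S^b$ to $D_+\times S^b$, relative to their common boundary. So these two manifolds are diffeomorphic relative to the boundary. In other words, $(\re^j\#\Sigma)\times S^b$ is diffeomorphic to $\re^j\times S^b$ by a map which is the identity outside a compact set.

Both are smoothings of the same piecewise linear manifold. By the relative uniqueness of smooth triangulations \cite[\S10]{Mu}, the diffeomorphism is isotopic, with compact support, to a piecewise linear homeomorphism $g_0$ of $\re^j\times S^b$.

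Identify $\re^j$ with $E_0$, and $S^b$ with the boundary of a polytope around $0$ in $E_0^\perp$. Extend $g_0$ homogeneously to a map $g$ of $V$. On $V-E_0=\re^j\times S^b\times\re_+$, we have $g=g_0\times\mathrm{id}$. Deforming the polytope radially to a round sphere only conjugates $g$ by an isotopy. So $\theta(g)=\pm\Sigma$.

Finally, $g$ is linear on the cones of a simplicial fan. Move the generators of this fan, and their images, to nearby rational vectors, keeping the map equal to the identity near $E_0-\{0\}$. This changes $g$ by an isotopy through maps of the same kind.
\end{proof}

\section{Piecewise linear homeomorphisms to balanced families}\label{germs}

All piecewise linear maps in this section are rational. We write $u_+=\max(u,0)$. We will use the fact that a piecewise linear function on a convex polyhedron is a maximum of minima of its affine pieces \cite{Ov}.

\subsection{Networks and sheets}
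Let $Z=V\oplus\re^q$, with coordinates $(a,y_1,\dots,y_q)$. A \emph{network} on $Z$ consists of a rational linear map $L\colon Z\to V$ and rational linear forms $u_1,\dots,u_q$, where $u_i$ depends only on $a,y_1,\dots,y_{i-1}$.

A \emph{sheet} is a piecewise linear map $z\colon V\to Z$ such that
\begin{itemize}
\item $L\circ z$ is the identity,
\item $a\circ z$ is a homeomorphism of $V$, and
\item for each $i$, on each cell of $z$, either $dy_i=0$ or $dy_i=du_i$.
\end{itemize}
A \emph{germ} is a homogeneous sheet. The tangent map $T_vz$ of a sheet at a point $v$, defined by $T_vz(h)=\lim_{\epsilon\to0^+}(z(v+\epsilon h)-z(v))/\epsilon$, is a germ. We say that $z$ is \emph{linear along} a subspace $E$ if $z(v+e)=z(v)+z(e)$ for all $v\in V$ and $e\in E$.

\begin{lem}\label{form}
For a network which has a sheet, there is a quadratic form $G$ on $Z$ of signature $(p,q)$, negative definite on $\ker a$, such that every sheet is isometric on each of its cells.
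\end{lem}

\begin{proof}
Put
$$G=|L|^2-C\sum_i\epsilon^{2i}\,y_i(y_i-u_i).$$
Each term in the sum vanishes on the tangent space to each cell of a sheet, so sheets are isometric on cells. On $\ker a$, in the variables $y_i'=\epsilon^iy_i$, the sum equals $|y'|^2+O(\epsilon)|y'|^2$. So $G$ is negative definite on $\ker a$ if $\epsilon$ is small and then $C$ is large. A cell of a sheet provides a positive $p$-plane, which gives the signature.
\end{proof}

An \emph{enlargement} of a network is obtained by inserting new variables $y$, anywhere in the order, in such a way that $L$ and the old forms $u_i$ are unchanged on the subspace where the new variables vanish. A sheet remains a sheet in any enlargement, with the new variables equal to zero. We will enlarge the network finitely many times, and apply Lemma \ref{form} only at the end.

\begin{lem}\label{special}
For $g$ as in Lemma \ref{cone}, some network has germs $z^0,z^1$ with $a\circ z^0=\mathrm{id}$ and $a\circ z^1=g$, which agree on a neighborhood of $E_0-\{0\}$.
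\end{lem}

\begin{proof}
Let $c(a)=g^{-1}(a)-a$. By the max--min representation, there are functions $y_i(a)=(u_i)_+$ such that each coordinate of $c$ is a linear combination of $a$ and the $y_i(a)$. Append $p$ more variables $y'\in V$, whose forms $u$ are these linear combinations. Put $L(a,y,y')=a+y'$. Then
$$z^0(v)=(v,y(v),0),\qquad z^1(v)=\big(g(v),\,y(g(v)),\,c(g(v))\big)$$
are germs, and they agree wherever $g(v)=v$.
\end{proof}

\subsection{Periodic extension}

\begin{lem}\label{periodic}
Let $z$ be a germ which is linear along a proper rational subspace $E$. Let $\Lambda\subset V/E$ be the lattice generated by a rational basis. In some enlargement, there is a sheet which equals $z$ near $E$, is linear along $E$, and has $\Lambda$-periodic derivative.
\end{lem}

\begin{proof}
Let $f=(a\circ z)^{-1}$, and write $z(f(a))=(a,y(a))$. This map is linear along $E'=f^{-1}(E)$. Choose a rational basis $n_1,\dots,n_k$ of a complement to $E'$, and write $a=e+\sum t_in_i$ with $e\in E'$.

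First we extend $f$. Choose rational vectors $\ell_i\in V$ representing a basis of $\Lambda$, with the orientation determined by $f$. By the disk theorem \cite[3.34]{RS}, the map $V/E'\to V/E$ induced by $f$ agrees near $0$ with a piecewise linear homeomorphism which intertwines translation by $4n_i$ with translation by $\ell_i$. A small motion of the vertices makes this homeomorphism rational. Lift it to $V$, cutting off the $E$-component of $f(\sum t_in_i)$ away from $t=0$. We obtain a homeomorphism $\tilde f$ of $V$ which equals $f$ near $E'$ and satisfies
$$\tilde f(a+e)=\tilde f(a)+f(e)\quad(e\in E'),\qquad \tilde f(a+4n_i)=\tilde f(a)+\ell_i.$$

Next we make the old variables periodic. Let $\psi\colon\re\to\re$ have $\psi(0)=0$, slope $0$ on $[-1,1]+4\Z$, and slope $1$ elsewhere. Then $t-2\psi(t)$ is $4$-periodic. Insert variables $\psi_1,\dots,\psi_k$ before the old ones, with forms $u=t_i$. In the old forms, replace $a$ by
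$$a^\flat=a-2\sum\psi_in_i.$$
Give the variables the values $\psi_i=\psi(t_i)$ and $y=y(a^\flat)$. These satisfy the condition on cells.

The difference $\tilde f(a)-L(a,y(a^\flat))$ depends only on $t$, vanishes near $t=0$, and changes by a constant vector when $t_i$ increases by $4$. After we add suitable multiples of the $\psi_i$ to $L$, it becomes a function $c$ on the torus $\re^k/4\Z^k$ which vanishes near $0$.

It remains to write each coordinate of $c$ as a linear combination of further variables. These must be functions of $t$ which vanish near $0$, have periodic derivative, and satisfy the condition on cells. Once this is done, we add these combinations to $L$, and the required sheet is the resulting map $a\mapsto(a,\psi,y,\dots)$ composed with $\tilde f^{-1}$.

Call a function of $t$ \emph{available} if it is an affine function plus a linear combination of finitely many such variables. If an available function vanishes near $0$, then its affine part is zero. So we must show that the coordinates of $c$ are available. We have two ways to produce available functions.
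\begin{itemize}
\item A periodic piecewise linear function of one coordinate $t_i$, with no break point at $0$, is available. Indeed, it is an affine function plus a combination of functions of $t_i$ with slopes $0$ and $1$ which vanish near $0$.
\item If $u$ is periodic and available, and either $u(0)\ne0$ or $u$ is constant near $0$, then $u_+$ is available. Indeed, one of $u_+$ and $(-u)_+=u_+-u$ vanishes near $0$, and we take it as a new variable.
\end{itemize}
So the set $\mathcal U$ of available periodic functions which are constant near $0$ is a $K$-vector space closed under $\max$ and $\min$.

Let $B=\prod J_i$ be a small rational box in the torus, with $0\notin B$ and no $J_i$ ending at $0$. Choose periodic functions $\kappa_i(t_i)\ge0$ which vanish exactly on $J_i$ and have no break point at $0$. For large $A$, the function
$$\beta=\Big(1-A\sum\kappa_i(t_i)\Big)_+$$
lies in $\mathcal U$, equals $1$ on $B$, and is supported in a slightly larger box. Choose periodic functions $s_i(t_i)>0$, with no break point at $0$, which have slope $1$ on $J_i$. For large $A'$, the function $\min(s_i,A'\beta)$ lies in $\mathcal U$ and agrees on $B$ with $t_i$ plus a constant. By the max--min representation, every piecewise linear function $h$ agrees on $B$ with some $h'\in\mathcal U$.

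If $h$ is supported in the interior of $B$, then
$$h=\max\big(-A''\beta',\min(h',A''\beta')\big)\in\mathcal U,$$
where $\beta'$ is the function above for a slightly smaller box and $A''$ is large. Each coordinate of $c$ is a sum of such functions $h$, namely multiples of the hat functions of a fine triangulation.
\end{proof}

\subsection{Balanced families}
A \emph{pair} is an ordered pair of germs $\omega=(z^0,z^1)$, regarded as a single map $V\to Z\oplus Z$. A \emph{family} is a finite list of pairs $\omega_1,\dots,\omega_w$, with repetitions allowed. For a pair $\alpha$ and a vector $v\in V$, put
$$F_\alpha(v)=\#\{i:T_v\omega_i=\alpha\}.$$
The family is \emph{balanced} if each $F_\alpha$ is an integer linear combination of indicator functions of linear subspaces of $V$. We use the same term for formal integer combinations of pairs.

\begin{prop}\label{balanced}
After an enlargement, every pair belongs to a balanced family.
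\end{prop}

\begin{proof}
Let $E$ be the largest subspace along which $\omega$ is linear. It is rational. We use induction on its codimension. If $E=V$, then $\omega$ alone is balanced.

Otherwise, apply Lemma \ref{periodic} to $z^0$ and then to $z^1$, with the same lattice $\Lambda$. Choose a rational $\Lambda$-periodic triangulation of $V/E$, with $0$ as a vertex, such that both extensions are affine over each simplex. Let $\omega_\sigma$ be their tangent pair over the interior of a simplex $\sigma$. The vertex $0$ gives $\omega$. We claim that
\begin{equation}\label{euler}
\sum_{\sigma\bmod\Lambda}(-1)^{\dim\sigma}\,\omega_\sigma
\end{equation}
is balanced.

We have $T_v\omega_\sigma=\omega_\tau$, where $\tau$ is the open simplex entered from the interior of $\sigma$ in the direction $v$. Let $v\notin E$, and fix a simplex $\tau$ to which $v$ is tangent. Let $J$ be the set of vertices of $\tau$ whose barycentric coordinates do not increase along $v$. This is a nonempty proper set of vertices. The faces $\sigma$ from which $v$ enters $\tau$ are exactly those containing $J$, and so their signs sum to zero. Thus the functions $F_\alpha$ of \eqref{euler} vanish off $E$. They are constant on $E$, and the claim follows.

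If $\dim\sigma>0$, then $\omega_\sigma$ is linear along a subspace larger than $E$. By induction, it belongs to a balanced family. Add one such family to \eqref{euler} for each $\sigma$ of odd dimension. The result is balanced, has no negative coefficients, and contains $\omega$.
\end{proof}

\section{Balanced families to labelled manifolds}\label{closing}

\subsection{Arrangements in arithmetic manifolds}
Let $M$ be a closed arithmetic hyperbolic manifold of simplest type. Thus $\Gamma_0=\pi_1M$ is commensurable with the integral orthogonal group of a form over a totally real field $K$, which has signature $(p,1)$ at one place and is definite at the others. Choose $o\in\Hy^p$ on a rational line. Put $V=o^\perp$, and write vectors of $\re^{p,1}$ as $v+so$.

For a rational subspace $E\subset V$, let $H_E=\Hy^p\cap(E\oplus\re o)$. The stabilizer of $H_E$ in $\Gamma_0$ acts cocompactly on $H_E$. It acts on $E^\perp\subset V$ through a finite group, since the form there is totally definite. So the subgroup $\Gamma_0^E$ fixing $E^\perp$ pointwise is also cocompact on $H_E$.

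After passing to a finite cover, we may assume that $\Gamma_0$ preserves orientation and is the fundamental group of a compact special cube complex \cite{BHW,BW}. Then, in any finite index subgroup of $\Gamma_0$, every quasiconvex subgroup is separable and is a retract of a finite index subgroup \cite{HW}. Separability has the following standard consequence.

\begin{itemize}
\item[(S)] Let a quasiconvex subgroup $\Delta$ act cocompactly on a closed set $A\subset\Hy^p$, and let $r>0$. Then $\Delta$ lies in a finite index subgroup whose other elements $\gamma$ all satisfy $d(A,\gamma A)>r$.
\end{itemize}

Fix a finite set $\mathcal A$ of rational hyperplanes in $V$ with intersection $\{0\}$. Its \emph{flats} are the intersections of its members, including $V$. Its \emph{faces} are the relatively open cones into which it cuts $V$. A \emph{model cone} is the image in $\Hy^p$, under $v\mapsto v+\sqrt{1+|v|^2}\,o$, of a closed union of faces, or any isometric copy of such a set.

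\begin{lem}\label{local-global}
There are constants $R_0$ and $L_0$, depending only on $\mathcal A$, with the following property. Let $U$ be a compact connected complex made of totally geodesic pieces, with a map to $\Gamma_0\backslash\Hy^p$ which is locally isometric on each piece. Suppose every geodesic segment of length at most $R_0$ in $\tilde U$ develops onto a shortest path in a model cone. Then the developing map $\tilde U\to\Hy^p$ is an $L_0$-bi-Lipschitz embedding. In particular, $\pi_1U$ injects into $\Gamma_0$ with quasiconvex image.
\end{lem}

\begin{proof}
The path metric on a model cone is bi-Lipschitz to the ambient metric. Indeed, if two of its points subtend a definite angle at $o$, we may join them through $o$. If they subtend a small angle $\vartheta$, their directions are joined in the link by a path of length $O(\vartheta)$, and we use the sector over this path.

There are finitely many model cones up to isometry. So geodesics of $\tilde U$ develop to paths which are uniformly bi-Lipschitz on the scale $R_0$. For large $R_0$, these are uniformly bi-Lipschitz on all scales, by the local-to-global principle for quasigeodesics \cite[Ch.~3]{CDP}.
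\end{proof}

Consider a set of flats which is closed under passing to smaller flats. We call a collection of groups $\Gamma_E$, indexed by these flats, \emph{$D$-good} if the following hold.
\begin{itemize}
\item Each $\Gamma_E$ has finite index in $\Gamma_0^E$.
\item For $F\subset E$, the group $\Gamma_F$ is the stabilizer of $H_F$ in $\Gamma_E$.
\item For each ball of radius $D$ in $H_E$, there is a single $\gamma\in\Gamma_E$ such that, for all flats $F\subset E$, any $\Gamma_E$-translate of $H_F$ meeting the ball is equal to $\gamma H_F$.
\end{itemize}
Then the closed manifolds $M_E=\Gamma_E\backslash H_E$ embed in one another, and $M_F\cap M_{F'}=M_{F\cap F'}$ in each $M_E$. Let $U$ be their union. Call a ball in $\tilde U$ \emph{centered} if, after a deck transformation, it develops bijectively onto a ball in $\bigcup_{F\supset E}H_F$ with center on $H_E$, for some $E$, and it meets no strata other than these $H_F$.

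\begin{lem}\label{centered}
For each $R$ there is a $D$ such that, for any $D$-good collection, every ball of radius $R$ in $\tilde U$ lies in a centered ball.
\end{lem}

\begin{proof}
There is a $\mu\ge1$ such that $d(x,H_{E\cap F})\le\mu\,d(x,H_F)$ for all flats $E,F$ and all $x\in H_E$. Take $D=(1+\mu)^pR$.

Given a ball $B(x,r)$, let $M_E$ be the smallest stratum containing the image of $x$. If this point is within distance $\mu r$ of a smaller stratum of $M_E$, move the center there and replace $r$ by $(1+\mu)r$. Starting from $r=R$, this process stops after at most $p$ steps. We may assume that the final center $x$ lies on $H_E$.

Let $F\supset E$. The translates of flats which meet $B(x,r)\subset H_F$ have the form $\gamma H_{F'}$ for a single $\gamma$. Since $H_E$ is one of them, $\gamma\in\Gamma_E$. If $F'\not\supset E$, then $\gamma H_{E\cap F'}$ passes within $\mu r$ of $x$, which we have excluded. So $F'\supset E$, and $\gamma H_{F'}=H_{F'}$. It follows that a path from $x$ of length less than $r$ stays in $\bigcup_{F\supset E}H_F$.
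\end{proof}

\begin{lem}\label{good}
For every $D$, there is a $D$-good collection indexed by all the flats.
\end{lem}

\begin{proof}
We show by induction on $k$ that such collections exist, for every $D$, on the flats of dimension at most $k$. For $k=0$, take the trivial group.

For the inductive step, let $R=\max(R_0,2L_0D)$. Choose a collection in dimensions at most $k$ which is $D$-good and to which Lemma \ref{centered} applies with this $R$. For a flat $E$ of dimension $k+1$, let $U=\bigcup_{F\subsetneq E}M_F$. By Lemmas \ref{centered} and \ref{local-global}, the complex $\tilde U$ embeds in $H_E$ with constant $L_0$, and $\Delta=\pi_1U$ is a quasiconvex subgroup of $\Gamma_0^E$.

A ball of radius $D$ in $H_E$ meets $\tilde U$ inside a centered ball. So the strata of $\tilde U$ which it meets are of the form $\gamma H_F$ for a single $\gamma\in\Delta$. By (S), we may choose $\Gamma_E\supset\Delta$ of finite index in $\Gamma_0^E$, such that all other translates of $\tilde U$ are at distance more than $2D$ from $\tilde U$.

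The third condition follows. An element of $\Gamma_E$ stabilizing $H_F$ lies in $\Delta$, and hence in $\Gamma_F$, because $\tilde U$ is embedded. This gives the second condition.
\end{proof}

Fix $D\ge R_0$ such that Lemma \ref{centered} holds with $R=R_0$, and fix a $D$-good collection on all the flats. Replace $M$ by its finite cover $M_V$. The submanifolds $M_E$ stratify $M$ and all its covers. We call the connected open strata \emph{tiles}, and the tiles of dimension zero \emph{vertices}. The metric completion of a tile is a compact convex manifold with corners.

In a centered ball of $\Hy^p$, every closed union of tiles is a cone on the center, and it agrees there with a model cone. Therefore
\begin{itemize}
\item[(Q)] Lemma \ref{local-global} applies to any connected closed union of tiles in a finite cover of $M$, and to any boundary component of a completed tile.
\end{itemize}

\subsection{Closing up}
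Let $X\to M$ be a finite cover, and let $x\in X$ lie in a tile over $M_E$, with $\dim E$ the dimension of the tile. A \emph{frame} at $x$ is a point of $H_E$ lying over the image of $x$ in $M$. The group $\Gamma_E$ permutes the frames simply transitively. A frame identifies a neighborhood of $x$ with an open set in $\Hy^p$, and it determines a frame at each nearby point.

Since $\Gamma_E$ fixes $E^\perp$, each point near $x$ has a well-defined \emph{normal component} $v\in E^\perp$. A \emph{labelling} of $X$ assigns to each $x$ a pair $\omega_x$ such that
\begin{itemize}
\item $\omega_x$ is linear along $E$, and is linear on each face of $\mathcal A$, and
\item a point near $x$ with normal component $v$ has the label $T_v\omega_x$.
\end{itemize}
In particular, labels are constant on tiles. The same definition applies with germs in place of pairs, and to coverings of a skeleton of $X$.

\begin{prop}\label{close}
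Let $\omega_1,\dots,\omega_w$ be a balanced family whose members are linear on the faces of $\mathcal A$. Then some connected finite cover of $M$ has a labelling in which $\omega_1$ is the label of a vertex.
\end{prop}

\begin{proof}
Each $F_\alpha$ is constant on faces. Since it is a combination of indicator functions of subspaces, it takes the same value $m_\alpha(E)$ on all the faces which span a given flat $E$.

Let $E'\subset E$ be flats. Let $v'$ lie in a face spanning $E'$, and let $v$ be such that $v'+\epsilon v$ lies in a face spanning $E$ for small $\epsilon>0$. Since $T_vT_{v'}\omega_i=T_{v'+\epsilon v}\,\omega_i$, we have
\begin{equation}\label{count}
\sum_{\beta\,:\,T_v\beta=\alpha}m_\beta(E')=m_\alpha(E).
\end{equation}

We construct, by induction on $k$, a finite cover $M_k\to M$ and a labelled covering $Y_k$ of degree $w$ of the $k$-skeleton of $M_k$. We require that, over each point of a tile of type $E$, exactly $m_\alpha(E)$ points have the label $\alpha$. For $k=0$, take $w$ points over the vertex of $M$, labelled $\omega_1,\dots,\omega_w$.

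Suppose $Y_k$ is given. Let $S$ be a boundary component of a completed $(k+1)$-dimensional tile of $M_k$, and pull $Y_k$ back to a covering of $S$. By (Q), the kernel of its monodromy is a quasiconvex subgroup of $\pi_1M_k$. So it is separable, and it has finite index in $\pi_1S$. There are only finitely many $S$. Hence there is a finite regular cover $M_{k+1}\to M_k$ such that the pullback of $Y_k$ is a trivial covering over every boundary component of every completed $(k+1)$-dimensional tile $P$ of $M_{k+1}$.

Consider such a boundary component, with $P$ of type $E$. To a point over it with label $\beta$, assign the \emph{inward label} $T_v\beta$, where $v$ points into $P$. The inward label is locally constant, and so it is constant on each of the $w$ copies of the boundary component. By \eqref{count}, exactly $m_\alpha(E)$ of these copies have inward label $\alpha$.

Now take $m_\alpha(E)$ copies of $P$ with label $\alpha$, for each $\alpha$. Attach them along each boundary component by any bijection which respects labels. Doing this for all $P$ gives $Y_{k+1}$.

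Finally, $Y_p$ is a labelled finite cover of $M$. Take a component containing a vertex labelled $\omega_1$.
\end{proof}

\section{Labelled manifolds to exotic smoothings}\label{final}

\subsection{Bending along a labelling}
Give $Z$ the form $G$ of Lemma \ref{form}. Let $W=Z\oplus\re o$, with $o$ a negative unit vector orthogonal to $Z$. Then $W\cong\re^{p,q+1}$, and $T_0=\ker a\oplus\re o$ belongs to $\mathcal T$. Each germ $z$ defines a map
$$\Phi_z\colon\Hy^p\to\hat\Hy,\qquad \Phi_z(v+so)=z(v)+so,$$
which is isometric and totally geodesic on each cone where $z$ is linear.

\begin{prop}\label{bend}
A labelling of a connected finite cover $X\to M$ by germs determines an $\Hy^{p,q}$-convex cocompact representation $\rho$ of $\pi_1X$, together with an equivariant homeomorphism $\Phi$ from $\Hy^p$ onto a spacelike graph. In a frame at $x$, the map $\Phi$ is given near $x$ by $\Phi_{z_x}$.
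\end{prop}

\begin{proof}
Suppose $z$ is linear along $E$. Since $G(z(v))=|v|^2$ for all $v$, the set $z(E^\perp)$ is orthogonal to $z(E)$. For $\gamma\in\Gamma_E$, let $\gamma^z\in\mathrm O(W)$ act as $\Phi_z\gamma\Phi_z^{-1}$ on $z(E)\oplus\re o$, and as the identity on the orthogonal complement. Then $\gamma\mapsto\gamma^z$ is a homomorphism, and
$$\Phi_z\circ\gamma=\gamma^z\circ\Phi_z.$$
If $z'=T_vz$ with $v\in E^\perp$, then $z'=z$ on $E$. So $\gamma^{z'}=\gamma^z$ for $\gamma\in\Gamma_E$. Also, $\Phi_{z'}=\Phi_z$ near every point with normal component $v$.

Define a bundle over $X$ whose fiber at $x$ is the quotient of $\{\text{frames at }x\}\times W$ by $\Gamma_E$, acting on $W$ through $\gamma\mapsto\gamma^{z_x}$. A frame at $x$ determines frames at nearby points, and so a local trivialization. By the previous paragraph, the transition functions are locally constant, and the maps $\Phi_{z_x}$ fit together to give a section. The holonomy and developing map are $\rho$ and $\Phi$.

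We claim that $\pr_T\circ\Phi$ is a homeomorphism for every $T\in\mathcal T$. The projection $\pr_T$ does not shorten spacelike vectors. So $\pr_T\circ\Phi$ is an immersion on each closed tile, and it does not shorten paths.

Work in a frame at a point $x$. For $T=T_0$, the map is $v+so\mapsto a(z_x(v))$, which is a homeomorphism. Move $T_0$ to $T$ along a path in $\mathcal T$. The Jacobians on the finitely many cones at $x$ never vanish, so they keep a common sign, and the local degree at $x$ remains $\pm1$. Hence $\pr_T\circ\Phi$ is a local homeomorphism. Since it does not shorten paths and $\Hy^p$ is complete, it is a covering of $W/T$. This proves the claim.

Write points of $\hat\Hy$ as $(\tan r)\,e+(\sec r)\,e'$, for unit vectors $e\in T^\perp$ and $e'\in T$. This identifies $\hat\Hy$ conformally with the product of an open $p$-dimensional hemisphere and $S^q$, the metric on $S^q$ being taken with a negative sign. The image of $\Phi$ is the graph of a map from the hemisphere to $S^q$. As the tiles are spacelike, this map strictly decreases distances. In these coordinates, that is exactly the inequality $\langle w,w'\rangle<-1$ for distinct points of the graph.

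So the image of $\Phi$ is a spacelike graph, and Theorem \ref{known}(1) applies.
\end{proof}

\subsection{Independent choices}
We now prove Theorem \ref{precise}.

Take $g$ from Lemma \ref{cone} and the pair $\omega_1=(z^0,z^1)$ from Lemma \ref{special}. Place $\omega_1$ in a balanced family by Proposition \ref{balanced}. This fixes the network, and hence $q$. Choose a rational line $\ell\not\subset E_0$ so close to $E_0$ that $z^0=z^1$ near $\ell-\{0\}$. Choose $\mathcal A$ such that $E_0$ and $\ell$ are flats, and such that every member of the family is linear on the faces of $\mathcal A$.

Proposition \ref{close} gives a finite cover $X$, with a labelling $x\mapsto(z^0_x,z^1_x)$ and a vertex $x_*$ labelled $\omega_1$. Define the \emph{support} of the labelling to be $\{x:z^0_x\ne z^1_x\}$. This is a closed union of tiles. Consider three subsets of $X$ through $x_*$:
\begin{itemize}
\item the component $\mathcal W$ of the support,
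\item the component $C$ of the preimage of $M_{E_0}$, and
\item the component $C'$ of the preimage of $M_\ell$, which is a closed geodesic.
\end{itemize}
The manifold $C$ is orientable, since its normal bundle is trivial. These three sets may meet at many points of $X$. However, in the ball of radius $R_0$ about a lift of $x_*$, they are cones which meet only at the vertex.

Let $U=\mathcal W\vee C\vee C'$ be their abstract wedge at $x_*$. A geodesic segment of length at most $R_0$ in $\tilde U$ either lies in a lift of one of the three pieces, or passes through a lift of the wedge point. In both cases it develops onto a shortest path in a model cone. By Lemma \ref{local-global}, the complex $\tilde U$ embeds in $\Hy^p$, and $\pi_1U$ is quasiconvex.

By (S) and virtual retraction, there is a finite cover $X_1\to X$ in which $U$ embeds, and whose fundamental group retracts onto $\pi_1U$. Let $X_m$ be the $m$-fold cyclic cover determined by
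$$\pi_1X_1\to\pi_1U\to\pi_1C'=\Z.$$
Then $\mathcal W\vee C$ lifts to $m$ disjoint copies $\mathcal W_i\vee C_i$ in $X_m$, with wedge points $x_i$. Each $\mathcal W_i$ is a component of the support of the lifted labelling.

For $I\subset\{1,\dots,m\}$, label $X_m$ by $z^1_x$ on $\bigcup_{i\in I}\mathcal W_i$, and by $z^0_x$ everywhere else. This is a labelling by germs, because $z^0_x=z^1_x$ at all points near $\mathcal W_i$ which are not on it. Let $\rho_I$ be the representation given by Proposition \ref{bend}.

\subsection{Computing the smoothing class}
We compare $\rho_I$ with $\rho_\emptyset$ by means of Lemma \ref{delta}(2). On the open set $O=X_m-\bigcup_{i\in I}\mathcal W_i$, the two labellings agree. So the two flat bundles and their sections agree there as well.

If $i\notin I$, then $C_i\subset O$. We may choose the same planes $T_x$ along $C_i$ for both representations, and then the two linearizations agree along $C_i$. So $\delta(\rho_I)-\delta(\rho_\emptyset)$ restricts to zero on $C_i$.

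If $i\in I$, then $C_i-\{x_i\}\subset O$. Let $B$ be a small ball about $x_i$, with the coordinate $v\in V$ given by the unique frame at $x_i$. This frame trivializes both flat bundles over $B$, compatibly with their identification over $O$. Choose the planes $T_x$ to be the same for both representations along $C_i\cup B$, and equal to $T_0$ on $B$. Identify $W/T_0$ with $V$ by means of $a$. Over $B$, the two linearizations are then
$$\lambda^\emptyset_v(v')=v'-v,\qquad \lambda^I_v(v')=g(v')-g(v),$$
and at the points of $C_i$ outside $B$ they agree.

Isotope $C_i$ inside $B$ to $\{v+\epsilon\chi(v)n:v\in E_0\}$, where $\chi$ is a cutoff function equal to $1$ near $0$. The cone $\mathcal W_i\cap B$ avoids a conical neighborhood of $E_0-\{0\}$. So for small $\epsilon$, the perturbed submanifold meets $\mathcal W_i$ only inside a disk in the affine plane $E_0+\epsilon n$. The two linearizations agree outside this disk, and on it they differ by the germs of $g$.

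Therefore the restriction of $\delta(\rho_I)-\delta(\rho_\emptyset)$ to $C_i$ is the pullback of $\theta(g)=\pm\Sigma$ by the map $C_i\to S^j$ collapsing the complement of the disk. For the appropriate orientation of $C_i$, this is the class of $C_i\#\Sigma$. Theorem \ref{precise} is proved.

\medskip
Now we complete the proof of Theorem \ref{main}. Apply Theorem \ref{precise} with $j=7$, taking $\Sigma$ of order $7$ in $\Theta_7=\Z/28$. Localized at the prime $7$, the space $\TO$ is $6$-connected with $\pi_7=\Z/7$. So the $7$-primary part of $[C_i,\TO]$ is $H^7(C_i;\Z/7)$, and the class of $C_i\#\Sigma$ generates it. Hence the $2^m$ classes $\delta(\rho_I)$ are distinct.

By Kazhdan--Margulis \cite{KM}, hyperbolic $p$-orbifolds have volume bounded below. So $|\mathrm{Isom}(X_m)|\le cm$, with $c$ independent of $m$. By Lemma \ref{delta}(3), the manifolds $N_{\rho_I}$ have at least $2^m/(cm)$ diffeomorphism types. They are all homeomorphic to $X_m$ by \cite{FJ1}. This proves Theorem \ref{main}.

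Finally, by Theorem \ref{known}(1) and Lemma \ref{delta}, the diffeomorphism type of $N_\rho$ is constant on components and is unchanged when $q$ is increased. It is also unchanged when $\rho$ is composed with an automorphism of the group. If $\rho$ preserves a totally geodesic copy of $\Hy^p$, then $N_\rho$ is isometric to $X_m$ by Mostow rigidity. Corollary \ref{components} follows.

\end{document}
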